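\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\cK{\mathcal{K}}
\def\one{\mathbf{1}}
\def\uin{u_{\mathrm{in}}}
\def\uout{u_{\mathrm{out}}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}{Problem}
\newtheorem{step}{Step}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global reconstruction in two-dimensional transport]{Global reconstruction for the two-dimensional multi-channel inverse transport problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary linear transport equation with bounded matrix-valued coefficients on a disc or, more generally, on a simple Riemannian surface. In two dimensions the albedo operator was known to determine the scattering kernel when this kernel is small. We remove the smallness assumption. The coefficients are recovered exactly, up to the natural gauge, by solving two families of linear integral equations, and the recovery is Lipschitz stable. We also give necessary and sufficient conditions for an operator to be an albedo operator. The method carries over to transport the non-local Riemann--Hilbert scheme used by Novikov and Santacesaria for the Schr\"odinger equation at high energy.
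\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the stationary transport equation
\begin{equation}\label{eq}
Xu(x,v)+\sigma(x,v)u(x,v)=\int_{S_x}k(x,v,v')u(x,v')\,dv',\qquad (x,v)\in SD,
\end{equation}
for a $\C^n$-valued function $u$, $n\ge1$, under the assumptions
\begin{gather}
D \text{ is a simple Riemannian surface},\label{assD}\\
\sigma \text{ and } k \text{ are bounded measurable functions with values in } M_n(\C).\label{assC}
\end{gather}
Here $SD$ is the unit circle bundle, $S_x$ is its fibre over $x$, and $X$ is the geodesic vector field. A surface is simple if it is smooth, compact and simply connected, with strictly convex boundary and no conjugate points. The basic example is a Euclidean disc, where $X=v\cdot\nabla_x$.

Equation \eqref{eq} is the standard model of optical tomography and neutron transport, with attenuation $\sigma$ and scattering kernel $k$. The metric describes a variable refractive index, and the $n$ channels describe polarization or energy groups.

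By a \emph{line} we mean an oriented unit speed geodesic $m:[0,|m|]\to D$ joining two boundary points. The set $\cL$ of lines carries the finite measure $dm=|\langle v,\nu\rangle|\,dx\,dv$, where $(x,v)=(m(0),\dot m(0))$, $\nu$ is the unit normal and $dx$ is arc length on $\partial D$. We write $u(m,t)$ for $u(m(t),\dot m(t))$, and
\[
\uin(m)=u(m,0),\qquad \uout(m)=u(m,|m|).
\]
A solution of \eqref{eq} is understood to belong to $L^1(SD)$, to be absolutely continuous along almost every line, and to have $\uin\in L^1(\cL)$. We assume that
\begin{equation}\label{assU}
\text{the only solution with } \uin=0 \text{ is } u=0.
\end{equation}
This holds, for example, in the subcritical case $n=1$, $k\ge0$, $\sigma(x,v')\ge\int k(x,v,v')\,dv$. Under \eqref{assU}, every element of $L^1(\cL)$ is the incoming trace of exactly one solution (Proposition \ref{prop}). The \emph{albedo operator} is the bounded operator on $L^1(\cL)$ defined by
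\[
\cA\,\uin=\uout .
\]
It does not change under the gauge transformations
\begin{equation}\label{gauge}
\sigma\mapsto W\sigma W^{-1}-(XW)W^{-1},\qquad k\mapsto W(x,v)\,k(x,v,v')\,W(x,v')^{-1},
\end{equation}
where $W$, $W^{-1}$, $XW$ are bounded and $W$ is the identity at both ends of each line; see \cite{ST}. We address two questions.

\begin{prob}\label{p1}
Recover $\sigma$ and $k$ from $\cA$, up to \eqref{gauge}.
\end{prob}

\begin{prob}\label{p2}
Decide which operators on $L^1(\cL)$ are albedo operators.
\end{prob}

In dimension $d\ge3$ and for $n=1$, Problem \ref{p1} was solved by Choulli and Stefanov \cite{CS}; see \cite{M1} for the Riemannian case, \cite{ST} for the gauge, and \cite{BJ,MST} for stability. In these dimensions two generic lines do not meet. Single scattering therefore produces a singular part of the kernel of $\cA$, from which $k$ can be read off.

This argument fails for $d=2$. Single and multiple scattering are then both described by functions, and the problem is formally determined: $k$ and the kernel of $\cA$ both depend on four variables. Stefanov and Uhlmann \cite{SU} proved uniqueness and stability when $\|k\|_{L^\infty}$ is small. McDowall \cite{M2} treated simple surfaces, again for small $k$. See also \cite{Ta} for weakly anisotropic scattering, and the surveys \cite{St,Ba}. To the best of our knowledge, it has remained open whether smallness is needed, even for $n=1$ in the Euclidean disc, and no answer to Problem \ref{p2} was available.

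We solve both problems under \eqref{assD}--\eqref{assU} alone. The algorithm of Section \ref{s3} recovers the coefficients exactly, using only linear integral equations (Theorem \ref{t1}). It is Lipschitz stable on bounded sets of coefficients (Theorem \ref{t2}). The solvability of its equations, together with one support condition, characterizes the albedo operators (Theorem \ref{t3}).

Our starting point is the scheme of Novikov and Santacesaria \cite{NS} for the multi-channel Schr\"odinger equation in the plane, which builds on \cite{F,Ma,No}. There a linear equation first converts the scattering amplitude into two amplitudes $h_\pm$ of Faddeev type. These are the data of a non-local Riemann--Hilbert problem, whose solution gives the wave function and then the potential. That scheme is approximate, because a $\bar\partial$-term is dropped, and its equations are solved at high energy. Without smallness, a related problem is known to be solvable generically \cite{LNV}.

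We show that the scheme has an exact counterpart for \eqref{eq}, in which analyticity on one side of a circle is replaced by vanishing on one side of a line. No smallness is needed, because both linear equations reduce to equations of Volterra type. For the first one, the ordering comes from a pencil of geodesics. For the second, lines are ordered by their distance from the point of reconstruction.

Some related ideas should be credited. Solutions vanishing on one side of a line are a familiar tool for planar resistor networks \cite{CM}. Triangular factorizations of scattering operators were used by Nizhnik \cite{Ni} for hyperbolic systems in the plane, where all characteristics point into one half-plane. The proof of sufficiency in Theorem \ref{t3} is a version of the dressing argument of \cite{ZS}.

\section{Faddeev functions}\label{s2}

We first remove the attenuation. Let $Y$ solve $\partial_tY(m,t)=-\sigma Y(m,t)$ with $Y(m,0)=I$, and put
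\begin{equation}\label{red}
T(m)=Y(m,|m|),\qquad \kappa(x,v,v')=Y(x,v)^{-1}k(x,v,v')Y(x,v').
\end{equation}
Replacing $u$ by $Yu$ turns \eqref{eq} into
\begin{equation}\label{eqK}
Xu=Ku,\qquad (Ku)(x,v)=\int_{S_x}\kappa(x,v,v')u(x,v')\,dv'.
\end{equation}
Conditions \eqref{assC} and \eqref{assU} are preserved, and $\cA=T\cS$, where $\cS$ is the albedo operator of \eqref{eqK}. Two pairs $(\sigma_j,k_j)$ are related by \eqref{gauge} if and only if they have the same $T$ and $\kappa$; the gauge is $W=Y_2Y_1^{-1}$. Thus Problem \ref{p1} asks for $T$ and $\kappa$. From now on ``solution'' refers to \eqref{eqK}, and we fix a bounded Borel representative of $\kappa$.

We use the following standard facts on simple surfaces; see \cite[Chapter 3]{PSU}. The surface $D$ lies in the interior of a larger simple surface $D_1$. For each $x\in D_1$, the map $\exp_x$ is a diffeomorphism from its domain onto $D_1$, and $\exp_x^{-1}$ is Lipschitz uniformly in $x$. Geodesics are minimizing, two different geodesics meet at most once, and a geodesic that leaves $D$ does not return. In polar coordinates $y=\exp_x(tv)$,
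\begin{equation}\label{polar}
dy=j(x,y)\,dt\,dv,\qquad j(x,y)\ge c\,d(x,y),\quad c>0.
\end{equation}
The Liouville measure on $SD$ is $dt\,dm$.

Two lines \emph{cross} if they meet transversally. In that case we write $m(t_{m\ell})=\ell(t_{\ell m})$ for the common point of $m$ and $\ell$, and $\alpha$ for the angle between them. The lines $\ell$ crossing a fixed $m$ are parametrized by $t=t_{m\ell}$ and their direction $v$ at $m(t)$, and
\begin{equation}\label{crof}
d\ell=|\sin\alpha|\,dt\,dv .
\end{equation}
For crossing lines, with common point $x$ and directions $v_m,v_\ell$ there, define
\[
\omega(m,\ell)=|\sin\alpha|^{-1},\qquad q(m,\ell)=\omega(m,\ell)\,\kappa(x,v_m,v_\ell).
\]
For all other pairs put $\omega=0$ and $q=0$. By \eqref{crof}, $\|q\|_{L^1(\cL\times\cL)}=\|\kappa\|_{L^1}$, and
\begin{equation}\label{Kq}
\int_0^t(Ku)(m,t')\,dt'=\int_{\{t_{m\ell}<t\}}q(m,\ell)\,u(\ell,t_{\ell m})\,d\ell .
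\end{equation}

Introduce the operators
\[
(Ja)(m,t)=a(m),\quad (Pg)(m)=\int_0^{|m|}g(m,t)\,dt,\quad (G_0g)(m,t)=\int_0^tg(m,t')\,dt'.
\]
A function $u$ is a solution with $\uin=a$ exactly when $u=Ja+G_0Ku$, and then $\uout-\uin=PKu$.

Next we attach a pencil of geodesics to each line $\ell$. Extend $\ell$ backwards to a point $z\in\partial D_1$. For $x\in D$, let $\vartheta_\ell(x)$ be the polar angle of $x$ seen from $z$, measured from the direction of $\ell$ with respect to a fixed orientation. This is a smooth function on $D$. Its level lines are geodesics and its zero set is $\ell$. Along any line, $\vartheta_\ell$ is either constant or has nonvanishing derivative, since a geodesic tangent to a level line coincides with it. Put
\[
\chi_\pm(m,\ell)=\begin{cases}1&\text{if }\pm\vartheta_\ell\text{ strictly decreases along }m,\\ 0&\text{otherwise,}\end{cases}
\qquad \chi_0(m,\ell)=0.
\]
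For crossing lines, let $\epsilon(m,\ell)=\pm1$ be the sign of the derivative of $\vartheta_\ell$ along $m$.

The analogues of Faddeev's Green operators are
\begin{equation}\label{G}
G_{s,\ell}=G_0-J\chi_s(\cdot,\ell)P,\qquad s\in\{0,+,-\}.
\end{equation}
They integrate from the beginning of $m$ if $\chi_s(m,\ell)=0$, and from the end of $m$ otherwise. Therefore
\begin{equation}\label{causal}
(G_{\pm,\ell}\,g)(x,v)\ \text{ depends only on $g$ over }\ \{y:\pm\vartheta_\ell(y)\le\pm\vartheta_\ell(x)\}.
\end{equation}

For each $\ell$ we define $M_n(\C)$-valued functions $\psi_s(\cdot\,;\ell)\in L^1(SD)$ and $h_s(\cdot,\ell)\in L^1(\cL)$ by
\begin{gather}
\psi_s(m,t;\ell)=\big(\one_{\{t>t_{m\ell}\}}-\chi_s(m,\ell)\big)q(m,\ell)+\big(G_{s,\ell}K\psi_s(\cdot\,;\ell)\big)(m,t),\label{psi}\\
h_s(m,\ell)=q(m,\ell)+\big(PK\psi_s(\cdot\,;\ell)\big)(m).\label{h}
\end{gather}
Equation \eqref{psi} is solved in Proposition \ref{prop}. For almost every $(m,\ell)$, its right-hand side gives $\psi_s$ a value at every $t$, and we always use this version. Finally, put
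\[
f=h_0,\qquad Q_s(m,\ell)=\chi_s(m,\ell)\,h_s(m,\ell).
\]
The function $\psi_0$ is the scattered field of a beam sent along $\ell$, and $f$ plays the role of the scattering amplitude. The fields $\psi_\pm$ accompany the same beam, but each of them lives on one side of $\ell$.

\section{Reconstruction algorithm}\label{s3}

The four steps below parallel Algorithm 2 of \cite{NS}. Their formulas are derived in Section \ref{s5}, and their equations are shown to be uniquely solvable in Section \ref{s6}. We identify a kernel on $\cL\times\cL$ with the corresponding integral operator.

\begin{step}[$\cA\longrightarrow T,f$]
For almost every $\ell$, as a coordinate ball $E\subset\cL$ shrinks to its centre $\ell$,
\begin{equation}\label{a1}
T(\ell)=\lim\frac1{|E|}\int_E\cA(\one_EI)(m)\,dm .
\end{equation}
Then $f$ is the kernel of $T^{-1}\cA-I$.
\end{step}

\begin{step}[$f\longrightarrow h_\pm$]
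For fixed $\ell$, find $h_\pm(\cdot,\ell)\in L^1(\cL)$ from
\begin{equation}\label{a2}
h_\pm(m,\ell)+\int_\cL f(m,m')\,\chi_\pm(m',\ell)\,h_\pm(m',\ell)\,dm'=f(m,\ell).
\end{equation}
\end{step}

\begin{step}[$h_\pm\longrightarrow\psi_0$]
For $x\in D$, form the kernel
\begin{equation}\label{B}
B_x(m,\ell)=\begin{cases}Q_+(m,\ell)&\text{if }\vartheta_\ell(x)<0,\\ Q_-(m,\ell)&\text{if }\vartheta_\ell(x)\ge0.\end{cases}
\end{equation}
For fixed $m$ and $x=m(t)$, find $\psi_0(m,t;\cdot)\in L^1(\cL)$ from
\begin{equation}\label{a3}
\psi_0(m,t;\ell)-\int_\cL\psi_0(m,t;\ell')\,B_x(\ell',\ell)\,d\ell'=B_x(m,\ell).
\end{equation}
\end{step}

\begin{step}[$\psi_0\longrightarrow\kappa$]
Put $\Theta=Q_--Q_+$. For crossing lines,
\begin{equation}\label{a4}
q(m,\ell)=\epsilon(m,\ell)\Big(\Theta(m,\ell)+\int_\cL\psi_0(m,t_{m\ell};\ell')\,\Theta(\ell',\ell)\,d\ell'\Big),
\end{equation}
and $\kappa=q/\omega$.
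\end{step}

Equation \eqref{a3} is the counterpart of the non-local Riemann--Hilbert problem. The two Cauchy projectors have become multiplication by the characteristic functions of $\{\ell:\vartheta_\ell(x)<0\}$ and of its complement. To first order in $\kappa$, the algorithm gives $h_\pm\approx f$ and $q\approx f$ on crossing pairs, which is the single scattering approximation.

\section{Function spaces and some estimates}\label{s4}

We write $|\cdot|$ for the operator norm of a matrix, and $\|\cdot\|$ for the norm of an operator on $L^1$. Let $M$ be a number such that
\begin{equation}\label{M}
\|\sigma\|_{L^\infty}\le M,\qquad \|k\|_{L^\infty}\le M,\qquad \|\cA\|\le M .
\end{equation}
The letter $C$ denotes constants depending only on $D$, $n$ and $M$. In particular, $\kappa$, $T$, $T^{-1}$ and $\cS$ are bounded by $C$.

From here on, a product of kernels means their composition. Let $\omega_j$ be the composition of $j$ copies of $\omega$, and define the symmetric kernel
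\[
\Omega(m,\ell)=1+\omega(m,\ell)+\omega_2(m,\ell).
\]

\begin{lem}\label{l1}
The kernels $\omega_j$ with $j\ge3$ are bounded, and
\begin{gather}
\sup_m\|\Omega(m,\cdot)\|_{L^{3/2}(\cL)}\le C,\qquad \Omega\Omega\le C\Omega,\qquad \Omega\Omega\Omega\le C,\label{Om}\\
\Omega(m,\ell)\le C\omega(m,\ell)\quad\text{if $m$ and $\ell$ cross}.\label{Om2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{crof}, $\int\omega(m,\ell)^{3/2}d\ell=|m|\int_0^{2\pi}|\sin\alpha|^{-1/2}d\alpha\le C$. Since $\omega$ is symmetric, Young's inequality for integral operators shows that it maps $L^{3/2}$ to $L^3$. By H\"older's inequality it maps $L^3$ to bounded functions. Hence the columns of $\omega_2$ are bounded in $L^3$, and $\omega_j$ is bounded for each $j\ge3$. Expanding the products gives \eqref{Om}.

For \eqref{Om2}, let $x\notin\ell$. The direction from $x$ to $\ell(t')$ turns at the rate $|\sin\alpha'|/j(x,\ell(t'))$, where $\alpha'$ is the angle at $\ell(t')$ between $\ell$ and the geodesic from $x$. Together with \eqref{crof} this gives
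\[
\omega_2(m,\ell)=2\iint\frac{dt\,dt'}{j(m(t),\ell(t'))}.
\]
Measure $t,t'$ from the crossing point. Then $j(m(t),\ell(t'))\ge c|tv_m-t'v_\ell|$, because the inverse exponential map at that point is Lipschitz. The substitution $z=tv_m-t'v_\ell$ has Jacobian $|\sin\alpha|$, so $\omega_2\le C|\sin\alpha|^{-1}$.
\end{proof}

Let $\cK$ be the space of measurable kernels $F:\cL\times\cL\to M_n(\C)$ with
\[
\|F\|_\cK=\operatorname*{ess\,sup}|F|/\Omega<\infty .
\]
By \eqref{Om}, $\cK$ is an algebra. Its elements act boundedly on $L^1(\cL)$ and $L^\infty(\cL)$, both from the left and from the right.

\begin{lem}\label{l2}
{\rm (a)} Let $F$ be a bounded operator on $L^1$ of a finite measure space, and suppose that some power of $F$ maps $L^1$ boundedly into $L^\infty$. If $I+F$ is injective or surjective, then it is invertible. This applies to every $F\in\cK$.

{\rm (b)} If $F\in\cK$ and $I+F$ is invertible on $L^1(\cL)$, then $(I+F)^{-1}-I\in\cK$. Its norm is bounded in terms of $\|F\|_\cK$ and $\|(I+F)^{-1}\|$.
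\end{lem}

\begin{proof}
An operator from $L^1$ to $L^\infty$ is weakly compact on $L^1$, and the product of two weakly compact operators on $L^1$ is compact \cite[VI.8]{DS}. So a power of $F$ is compact, and $I+F$ is Fredholm of index zero. For $F\in\cK$, the kernel $F^3$ is bounded by \eqref{Om}.

For (b), write $(I+F)^{-1}=I-F+F^2-F^3(I+F)^{-1}$. The last term maps $L^1$ to $L^\infty$, so it has a bounded kernel.
\end{proof}

The next lemma takes the place of smallness.

\begin{lem}\label{l3}
Let $\Sigma$ be a finite measure space and $r$ a real measurable function on it. Let $V$ be a kernel with $\|V(\cdot,z')\|_{L^{3/2}}\le A$ for almost every $z'$. Suppose that $V(z,z')=0$ for almost every pair with $r(z)\le r(z')$. Then
\[
\|V^N\|\le A^N\big(|\Sigma|^N/N!\big)^{1/3},\qquad N\ge1 .
\]
In particular $I\pm V$ is invertible on $L^1(\Sigma)$, with a bound depending only on $A$ and $|\Sigma|$.
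\end{lem}

\begin{proof}
The norm of $V^N$ is at most the essential supremum over $z_0$ of
\[
\int_{r(z_1)<\dots<r(z_N)}\ \prod_{i=1}^N|V(z_i,z_{i-1})|\,dz_1\cdots dz_N .
\]
By symmetry, the domain of integration has measure at most $|\Sigma|^N/N!$. The $L^{3/2}$ norm of the integrand is at most $A^N$, as one sees by integrating in $z_N$ first. H\"older's inequality finishes the proof.
\end{proof}

\begin{prop}\label{prop}
{\rm (a)} For any bounded $\kappa$ and any $\ell$, the operators $I-G_{\pm,\ell}K$ are invertible on $L^1(SD)$. The inverses are bounded in terms of $D$ and $\|\kappa\|_{L^\infty}$. If $I-G_0K$ is injective or surjective, then it is invertible.

{\rm (b)} Under \eqref{assU} and \eqref{M}, we have $\|(I-G_0K)^{-1}\|\le C$. Moreover, for almost every $(m,\ell)$ and all $t$,
\begin{gather}
|\psi_s(m,t;\ell)|+|h_s(m,\ell)|\le C\,\Omega(m,\ell),\qquad s\in\{0,+,-\},\label{bound}\\
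\psi_\pm(m,t;\ell)=0\quad\text{if }\pm\vartheta_\ell(m(t))<0,\label{supp}\\
h_\pm(m,\ell)=0\quad\text{if }\pm\vartheta_\ell<0\text{ on all of }m.\label{tri}
\end{gather}
\end{prop}

\begin{proof}
(a) Put $\langle u\rangle(x)=\int_{S_x}|u(x,v)|\,dv$. By \eqref{causal} and \eqref{polar},
\[
\langle G_{\pm,\ell}Ku\rangle(x)\le C\int_{\{\pm\vartheta_\ell(y)\le\pm\vartheta_\ell(x)\}}\frac{\langle u\rangle(y)}{d(x,y)}\,dy .
\]
The kernel $1/d(x,y)$ is uniformly in $L^{3/2}(D)$, and the level sets of $\vartheta_\ell$ are null. Lemma \ref{l3}, with $r=\pm\vartheta_\ell$, shows that the Neumann series for $(I-G_{\pm,\ell}K)^{-1}$ converges, uniformly in $\ell$.

Now let $G=G_{s,\ell}$ with any $s$. We have $|GKu|(m,t)\le(P|Ku|)(m)$. By \eqref{Kq},
\begin{equation}\label{maj}
|u(m,t)|\le b(m)\ \text{ for all } t\quad\Longrightarrow\quad (P|Ku|)(m)\le C(\omega b)(m).
\end{equation}
Therefore
\begin{equation}\label{four}
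|(GK)^4u|\le C\,\omega_3\,P|Ku|\le C\|u\|_{L^1}.
\end{equation}
So Lemma \ref{l2}(a) applies to $I-G_0K$.

(b) By \eqref{assU} and (a), the operator $I-G_0K$ is invertible. Let
\[
U=(I-G_0K)^{-1}J,
\]
so that $Ua$ is the solution with incoming trace $a$, and $\cS=I+PKU$. Fix any $\ell$, and put $G=G_{+,\ell}$, $\chi=\chi_+(\cdot,\ell)$. From $G_0=G+J\chi P$ we obtain
\begin{align*}
U&=(I-GK)^{-1}J\big(I+\chi(\cS-I)\big),\\
(I-G_0K)^{-1}&=(I+U\chi PK)(I-GK)^{-1}.
\end{align*}
This gives the bound on the inverse.

Let $p$ be the first term on the right of \eqref{psi}, and let $G=G_{s,\ell}$. Then $|p|\le C\omega(m,\ell)$, so $p$ is bounded in $L^1(SD)$ uniformly in $\ell$. Hence \eqref{psi} has a unique solution $\psi_s=(I-GK)^{-1}p$, which is bounded in $L^1(SD)$ and measurable in $\ell$. Write
\[
\psi_s=\sum_{i=0}^3(GK)^ip+(GK)^4\psi_s .
\]
By \eqref{maj}, the $i$-th term of the sum is at most $C\omega_{i+1}(m,\ell)$. The last term is bounded by \eqref{four}. This proves \eqref{bound} for $\psi_s$, and \eqref{maj} then gives it for $h_s$.

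For $s=\pm$, the function $p$ vanishes where $\pm\vartheta_\ell<0$. By \eqref{causal}, so does every term of the Neumann series. Thus $K\psi_\pm=0$ almost everywhere over $\{\pm\vartheta_\ell<0\}$. Now \eqref{supp} follows from \eqref{psi} and \eqref{causal}, and \eqref{tri} follows from \eqref{h}.
\end{proof}

\section{Derivation of the formulas and equations of Section \ref{s3}}\label{s5}

Assume \eqref{assD}--\eqref{assU}. Using \eqref{G} and \eqref{h}, rewrite \eqref{psi} as
\begin{equation}\label{psi2}
\psi_s(m,t;\ell)=\one_{\{t>t_{m\ell}\}}\,q(m,\ell)+\int_0^tK\psi_s(m,t';\ell)\,dt'-Q_s(m,\ell).
\end{equation}
Thus $\psi_s(m,\cdot\,;\ell)$ is continuous except for a jump of size $q(m,\ell)$ at $t_{m\ell}$.

For $a\in L^1(\cL)$, put
\begin{equation}\label{sup}
u(m,t)=a(m)+\int_\cL\psi_s(m,t;\ell)\,a(\ell)\,d\ell .
\end{equation}
Integrate \eqref{psi2} against $a(\ell)$, which is justified by \eqref{bound}. By \eqref{Kq}, the first term contributes $G_0KJa$. So $u=J(I-Q_s)a+G_0Ku$. In other words, $u$ is a solution, and
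\begin{equation}\label{traces}
\uin=(I-Q_s)a,\qquad \uout-\uin=h_sa .
\end{equation}

Take $s=0$, where $Q_0=0$. We find that \eqref{sup} represents $Ua$, and that
\[
\cS=I+f,\qquad \cA=T+Tf,\qquad \|f\|_\cK\le C .
\]
By \eqref{Om} and H\"older's inequality,
\begin{equation}\label{small}
\|\one_E\,Tf\,\one_E\|\le C|E|^{1/3}\quad\text{for measurable }E\subset\cL .
\end{equation}
Formula \eqref{a1} now follows from the Lebesgue differentiation theorem.

Next, fix $\ell$ and subtract \eqref{psi2} with $s=0$ from \eqref{psi2} with $s=\pm$. The difference $\psi_\pm-\psi_0$ is a solution with incoming trace $-Q_\pm(\cdot,\ell)$, so it equals $-UQ_\pm(\cdot,\ell)$. Applying $PK$ gives $h_\pm-f=-fQ_\pm$, which is \eqref{a2}. Writing out $U$ gives, for almost every $(m,\ell)$ and all $t$,
\begin{equation}\label{star}
\psi_\pm(m,t;\ell)=\psi_0(m,t;\ell)-Q_\pm(m,\ell)-\int_\cL\psi_0(m,t;\ell')\,Q_\pm(\ell',\ell)\,d\ell' .
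\end{equation}
The integral here is continuous in $t$.

Let $x=m(t)$. For each $\ell$ not passing through $x$, choose the sign in \eqref{star} so that $\pm\vartheta_\ell(x)<0$. This is the sign used in \eqref{B}, and the left-hand side vanishes by \eqref{supp}. The lines through $x$ form a null set. Hence \eqref{a3} holds for almost every $m$ and every $t$.

Finally, let $m$ cross $\ell$, and write $\epsilon=\epsilon(m,\ell)$. By \eqref{supp}, $\psi_\epsilon(m,t;\ell)=0$ for $t<t_{m\ell}$, and $\psi_{-\epsilon}(m,t;\ell)=0$ for $t>t_{m\ell}$. So \eqref{star} gives both one-sided limits of $\psi_0$:
\[
\psi_0(m,t_{m\ell}\pm0;\ell)=Q_{\mp\epsilon}(m,\ell)+\int_\cL\psi_0(m,t_{m\ell};\ell')\,Q_{\mp\epsilon}(\ell',\ell)\,d\ell' .
\]
Their difference is the jump $q(m,\ell)$. Since $Q_{-\epsilon}-Q_\epsilon=\epsilon\Theta$, this is \eqref{a4}.

\section{Global uniqueness, Lipschitz stability and characterization}\label{s6}

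\begin{theo}[Exactness of the algorithm]\label{t1}
Assume \eqref{assD}--\eqref{assU}. Then equations \eqref{a2} and \eqref{a3} are uniquely solvable, and Steps 1--4 recover $T$ and $\kappa$ from $\cA$. In particular, two pairs $(\sigma,k)$ have the same albedo operator if and only if they are related by a gauge transformation \eqref{gauge}.
\end{theo}

\begin{theo}[Lipschitz stability]\label{t2}
Assume \eqref{assD}, and let $(\sigma_j,k_j)$, $j=1,2$, satisfy \eqref{assC}, \eqref{assU} and \eqref{M}. Then, with $C=C(D,n,M)$,
\begin{gather}
\|T_1-T_2\|_{L^\infty}+\|\kappa_1-\kappa_2\|_{L^1}\le C\|\cA_1-\cA_2\|,\label{st1}\\
\|\kappa_1-\kappa_2\|_{L^\infty}\le C\|f_1-f_2\|_\cK .\label{st2}
\end{gather}
\end{theo}

\begin{theo}[Characterization]\label{t3}
Assume \eqref{assD}. An operator $\cA$ on $L^1(\cL)$ is the albedo operator of a pair $(\sigma,k)$ satisfying \eqref{assC} and \eqref{assU} if and only if $\cA=T(I+f)$, where $f\in\cK$ and the following conditions hold.
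\begin{itemize}
\item[(i)] $T$ is a measurable matrix function, and $T(m)$, $T(m)^{-1}$ and $(T(m)-I)/|m|$ are essentially bounded.
\item[(ii)] The operators $I+f\chi_\pm(\cdot,\ell)$, $\ell\in\cL$, have uniformly bounded inverses on $L^1(\cL)$.
\item[(iii)] The solutions $h_\pm$ of \eqref{a2} satisfy \eqref{tri} almost everywhere.
\item[(iv)] The operators $I-B_x$, $x\in D$, have uniformly bounded inverses on $L^1(\cL)$.
\end{itemize}
\end{theo}

We prove these statements by following the steps of the algorithm.

\begin{proof}[Proof of Theorem \ref{t1} ($f\longrightarrow h_\pm$)]
Fix $\ell$ and a sign, and put $\chi=\chi_\pm(\cdot,\ell)$, $G=G_{\pm,\ell}$. Given $b\in L^1(\cL)$, let
\[
u=(I-GK)^{-1}J\chi b,\qquad h=b-PKu .
\]
By \eqref{G}, $u=J\chi h+G_0Ku$. So $u=U\chi h$ and $PKu=f\chi h$, that is, $(I+f\chi)h=b$. Also $\|h\|_{L^1}\le C\|b\|_{L^1}$. By Lemma \ref{l2}, the operator $I+f\chi$ is invertible and
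\begin{equation}\label{inv1}
\big\|(I+f\chi_\pm(\cdot,\ell))^{-1}-I\big\|_\cK\le C\quad\text{for all }\ell\in\cL .
\end{equation}
Thus \eqref{a2} determines $h_\pm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} ($h_\pm\longrightarrow\psi_0\longrightarrow\kappa$)]
Fix $x\in D$. Let $s(\ell)$ be the sign for which $B_x(\cdot,\ell)=Q_{s(\ell)}(\cdot,\ell)$. Given $a\in L^1(\cL)$, put
\[
u(m,t)=a(m)+\int_\cL\psi_{s(\ell)}(m,t;\ell)\,a(\ell)\,d\ell .
\]
This is a sum of two functions of the form \eqref{sup}. By \eqref{traces}, it is the solution with $\uin=(I-B_x)a$.

Let $r(m)$ be the distance from $x$ to the line $m$, and let $t_m$ be the first parameter at which it is attained. Then
\[
u(m,t_m)=\big((I+V)a\big)(m),\qquad V(m,\ell)=\psi_{s(\ell)}(m,t_m;\ell),
\]
and $|V|\le C\Omega$ by \eqref{bound}.

We claim that $V$ is of Volterra type. Discard the null set of pairs in which $\ell$ passes through $x$ or $m(t_m)$, and those for which \eqref{supp} fails. We have $s(\ell)\vartheta_\ell(x)<0$. If $V(m,\ell)\ne0$, then $s(\ell)\vartheta_\ell(m(t_m))>0$ by \eqref{supp}. So $\ell$ meets the open geodesic segment from $x$ to $m(t_m)$, and therefore
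\[
r(\ell)<d(x,m(t_m))=r(m).
\]
Lemma \ref{l3} now gives $\|(I+V)^{-1}\|\le C$.

On the other hand, $|u(m,t_m)|\le|\uin(m)|+(P|Ku|)(m)$, and $\|u\|_{L^1}\le C\|\uin\|_{L^1}$. Hence
\[
\|a\|_{L^1}\le C\|(I+V)a\|_{L^1}\le C\|\uin\|_{L^1}=C\|(I-B_x)a\|_{L^1}.
\]
By Lemma \ref{l2}, the operator $I-B_x$ is invertible and
\begin{equation}\label{inv2}
\big\|(I-B_x)^{-1}-I\big\|_\cK\le C\quad\text{for all }x\in D .
\end{equation}
Elements of $\cK$ also act on $L^1(\cL)$ from the right. So \eqref{a3} has the unique solution
\[
\psi_0(m,t;\cdot)=B_x(m,\cdot)(I-B_x)^{-1}.
\]
Formula \eqref{a4} then gives $\kappa$. The statement on the gauge follows from the remarks after \eqref{eqK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Superscripts $1,2$ refer to the two media. Put
\[
\delta=|f_1-f_2|,\qquad \delta^\sharp=\delta+\Omega\delta+\delta\Omega+\Omega\delta\Omega .
\]
By \eqref{Om}, $\Omega\delta^\sharp+\delta^\sharp\Omega\le C\delta^\sharp$. Subtracting the two equations \eqref{a2} gives
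\[
\big(I+f_1\chi_\pm(\cdot,\ell)\big)(h^1_\pm-h^2_\pm)(\cdot,\ell)=\big((f_1-f_2)(I-Q^2_\pm)\big)(\cdot,\ell).
\]
So $|h_\pm^1-h_\pm^2|\le C\delta^\sharp$, by \eqref{inv1} and \eqref{bound}. Subtracting the two equations \eqref{a3} gives
\[
(\psi^1_0-\psi^2_0)(m,t;\cdot)\,(I-B_x^1)=(B^1_x-B^2_x)(m,\cdot)+\psi^2_0(m,t;\cdot)\,(B^1_x-B^2_x).
\]
So $|\psi_0^1-\psi_0^2|(m,t;\cdot)\le C\delta^\sharp(m,\cdot)$ for almost every $m$ and every $t$, by \eqref{inv2} and \eqref{bound}. Formula \eqref{a4} now yields
\begin{equation}\label{point}
|q_1-q_2|\le C\delta^\sharp\quad\text{almost everywhere.}
\end{equation}

Since $\delta^\sharp\le C\|f_1-f_2\|_\cK\,\Omega$, estimate \eqref{st2} follows from \eqref{point} and \eqref{Om2}. Integrating \eqref{point} gives
\[
\|\kappa_1-\kappa_2\|_{L^1}\le C\|\delta\|_{L^1(\cL\times\cL)}\le C\|f_1-f_2\|=C\|T_1^{-1}\cA_1-T_2^{-1}\cA_2\| .
\]
It remains to note that $\|T_1-T_2\|_{L^\infty}\le\|\cA_1-\cA_2\|$. Indeed, let $c<\|T_1-T_2\|_{L^\infty}$. There are a unit vector $\xi$ and sets $E$ of arbitrarily small positive measure on which $|(T_1-T_2)\xi|>c$. Apply $\cA_1-\cA_2$ to $\xi\one_E/|E|$ and use \eqref{small}. This proves \eqref{st1}.
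\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Condition (i) is necessary by \eqref{red}. The necessity of $f\in\cK$ and of (ii)--(iv) is contained in \eqref{bound}, \eqref{inv1}, \eqref{tri} and \eqref{inv2}.

Conversely, let $T$ and $f$ satisfy the conditions. In this proof the constants depend on $T$ and $f$. It suffices to find a bounded $\kappa$ for which \eqref{eqK} satisfies \eqref{assU} and has the albedo operator $I+f$. Indeed, choose a bounded measurable logarithm of $T$, equal to the principal one where $|T-I|\le1/2$. Then $\sigma(m,t)=-|m|^{-1}\log T(m)$ is bounded by (i), and $k$ is defined by \eqref{red}.

\emph{Construction of $\kappa$.} The function $\chi_\pm(\cdot,\ell)$ is continuous in measure with respect to $\ell$, so the inverses in (ii) are strongly continuous in $\ell$. Hence the solutions $h_\pm$ of \eqref{a2} are measurable, and they lie in $\cK$ by Lemma \ref{l2}(b). Choose Borel representatives with $|h_\pm|\le C\Omega$ everywhere.

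For every $x\in D$ and $m\in\cL$, put $R_x(m,\cdot)=B_x(m,\cdot)(I-B_x)^{-1}$. By (iv) and Lemma \ref{l2}(b), $|R_x(m,\cdot)|\le C\Omega(m,\cdot)$. The operator $I-B_x$ is then invertible on the space of everywhere defined bounded measurable functions with the supremum norm, and
\begin{equation}\label{ax}
a_x(m):=\big((I-B_x)^{-1}a\big)(m)=a(m)+\int_\cL R_x(m,\ell)\,a(\ell)\,d\ell .
\end{equation}
The kernel $B_x-B_y$ vanishes unless $\ell$ meets the segment from $x$ to $y$. Such lines form a set of measure at most $4d(x,y)$, by \eqref{crof}. So $B_x-B_y$ has norm at most $Cd(x,y)^{1/3}$ on this space. Consequently $x\mapsto a_x$ is continuous in the supremum norm, and $x\mapsto R_x(m,\cdot)$ is continuous in $L^1(\cL)$.

Define $q$ on crossing pairs by \eqref{a4}, with $\psi_0(m,t;\cdot)=R_{m(t)}(m,\cdot)$. Then $|q|\le C\Omega$, so $\kappa=q/\omega$ is bounded by \eqref{Om2}.

\emph{The equation.} For bounded $a$, put $u(m,t)=a_{m(t)}(m)$. Let $x=m(t')$ and $y=m(t'')$ with $t'<t''$. We have
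\[
a_y-a_x=(I-B_x)^{-1}(B_y-B_x)a_y .
\]
By \eqref{B}, $(B_y-B_x)(\cdot,\ell)$ equals $\epsilon(m,\ell)\Theta(\cdot,\ell)$ when $t'<t_{m\ell}<t''$, and it vanishes for almost all other $\ell$. Therefore $u(m,t'')-u(m,t')$ equals
\[
\int_{\{t'<t_{m\ell}<t''\}}\epsilon(m,\ell)\Big(\Theta(m,\ell)+\int_\cL R_x(m,\ell')\,\Theta(\ell',\ell)\,d\ell'\Big)a_y(\ell)\,d\ell .
\]
Sum this over a partition of $[0,t]$ and let the mesh tend to zero. For each $\ell$, the corresponding points $x$ and $y$ tend to the crossing point, so $a_y(\ell)\to u(\ell,t_{\ell m})$. The inner integral converges for almost every $\ell$, because $R_x(m,\cdot)$ converges in $L^1$ and $\Omega(m,\cdot)\Omega(\cdot,\ell)$ is an integrable majorant. The outer integrand is dominated by $C\Omega(m,\ell)\sup|a|$. In the limit we obtain
\[
u(m,t)-u(m,0)=\int_{\{t_{m\ell}<t\}}q(m,\ell)\,u(\ell,t_{\ell m})\,d\ell .
\]
By \eqref{Kq}, $u$ is a solution of \eqref{eqK}.

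\emph{The traces.} For $x\in D$, let $h_x(\cdot,\ell)=h_{s(\ell)}(\cdot,\ell)$, where $s(\ell)$ is the sign used in \eqref{B}. Suppose that $x$ is an endpoint of $m$. If $\ell$ does not meet $m$, then $s(\ell)\vartheta_\ell<0$ on all of $m$, so $h_x(m,\ell)=0$ by (iii). If $\ell$ crosses $m$ at an interior point, then $\chi_{s(\ell)}(m,\ell)$ equals $0$ when $x=m(0)$, and equals $1$ when $x=m(|m|)$. Thus, for almost every $m$,
\[
B_x(m,\cdot)=0\ \text{ at } x=m(0),\qquad B_x(m,\cdot)=h_x(m,\cdot)\ \text{ at } x=m(|m|).
\]
The first identity gives $\uin=a$. Equation \eqref{a2} says that $h_x=f(I-B_x)$, so
\[
(I+f)a=(I-B_x+h_x)a_x .
\]
Evaluating this at $m$, with $x=m(|m|)$, and using the second identity, we get $\uout=(I+f)a$. By \eqref{ax}, $\|u\|_{L^1}\le C\|a\|_{L^1}$. By density, every $a\in L^1(\cL)$ is therefore the incoming trace of a solution whose outgoing trace is $(I+f)a$.

\emph{Condition \eqref{assU}.} We have shown that the range of $I-G_0K$ contains the range of $J$. For any $\ell$, the operator
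\[
I-G_{+,\ell}K=(I-G_0K)+J\chi_+(\cdot,\ell)PK
\]
is surjective by Proposition \ref{prop}(a). Hence $I-G_0K$ is surjective, and so it is invertible by the same proposition. Thus \eqref{assU} holds, and the albedo operator of \eqref{eqK} is $I+f$.
\end{proof}

\begin{rem}
Suppose that $n=1$ and that $\sigma=\sigma(x)$ is real. Then $T=\exp(-P\sigma)$. The geodesic X-ray transform on a simple surface is injective on $L^2(D)$; see \cite{Mu,PSU}. So no gauge freedom remains, and $\cA$ determines $\sigma$ and $k$ themselves. This is the uniqueness statement of \cite{SU,M2} without the smallness assumption. The same conclusion holds for $n\ge2$ and smooth $\sigma=\sigma(x)$, by the injectivity of the non-abelian X-ray transform \cite{PS}.
\end{rem}

\begin{rem}
The algorithm also applies to noisy data, which need not come from any medium. Let $f'\in\cK$ satisfy $\|f'-f\|_\cK\le\delta_0(D,n,M)$, with $\delta_0$ small enough. By \eqref{inv1}, \eqref{inv2} and the Neumann series, Steps 2 and 3 remain uniquely solvable for $f'$, with similar bounds. The proof of \eqref{st2} uses only these bounds and the equations of the algorithm. So the output $\kappa'$ satisfies $\|\kappa'-\kappa\|_{L^\infty}\le C\|f'-f\|_\cK$.
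\end{rem}

\begin{rem}
The constants furnished by Lemma \ref{l3} grow very fast with $M$, and we have not tried to optimize them. The proofs use both the boundedness of $k$ and the absence of conjugate points. We make no claim when either assumption fails.
\end{rem}

\end{document}
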